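\documentclass[reqno]{amsart}
\usepackage[a4paper,textwidth=16cm]{geometry}
\usepackage{mathtools,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

\title[Stability of convex hypersurfaces]{H\"older stability of convex hypersurfaces:\\ Cohn-Vossen's problem in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two convex bodies in $\R^N$, $N\ge3$, of diameter at most one, whose boundaries are intrinsically isometric up to an additive error $\eps$. We prove that the almost isometry is within $C\eps^\alpha$ of a rigid motion, where $C$ and $\alpha>0$ depend only on $N$. No smoothness, strict convexity, or lower bound on the inradius is assumed. This answers Cohn-Vossen's stability question in all dimensions $N\ge4$.
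\end{abstract}

\maketitle

\section{Introduction}
How much of the shape of a surface is encoded in the lengths of its curves is a basic question in geometry and in the mechanics of thin structures. For the boundary $\Sigma$ of a convex body in $\R^N$, these lengths are recorded by the intrinsic metric
\begin{equation}\label{intrinsic}
d(x,y)=\inf\{\text{length of }c\colon c\text{ is a curve in }\Sigma\text{ from }x\text{ to }y\}.
\end{equation}
Rigidity means that $d$ determines $\Sigma$ up to a rigid motion. Stability asks how far $\Sigma$ can move if $d$ is only known up to an error $\eps$.

For deformations of full-dimensional bodies, questions of this type are answered by the estimate of \textsc{Friesecke, James, and M\"uller} \cite{FJM} and by the nonlinear Korn inequalities of \textsc{Ciarlet and Mardare} \cite{CM}. Their counterparts on surfaces also require control of the second fundamental form, see \cite{CGM}. On closed convex surfaces, convexity is expected to replace this information.

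In $\R^3$, rigidity goes back to Cauchy and Alexandrov for polyhedra and to Cohn-Vossen and Herglotz for smooth surfaces. The general case is due to \textsc{Pogorelov} \cite{Pog}. The stability question is known as Cohn-Vossen's problem. \textsc{Volkov} \cite{Vol} published a solution with the rate $\eps^{1/24}$; see \cite{Bel} for an application. However, \textsc{Prosanov} \cite[Section~1]{Pro} reports that he could not reconstruct important steps of this proof.

For $N\ge4$, rigidity was proved by \textsc{Sen'kin} for hypersurfaces of class $C^1$, see \cite{Sen}. Recently, \textsc{Borisenko} removed the regularity assumption \cite{Bor1} and obtained a local version at points of strict convexity \cite{Bor2}. We are not aware of any rate for general convex hypersurfaces in these dimensions. The proofs in \cite{Bor1,Sen} need the average of two isometric hypersurfaces to be locally convex. In \cite{Bor1} this is deduced from the tangent cones, about which an additive error in the metric leaves no information.

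In this article we prove a H\"older estimate for arbitrary convex bodies in every dimension $N\ge3$, see Theorem~\ref{main}. The new case is $N\ge4$, and it is obtained by induction on $N$. In view of the concerns in \cite{Pro}, we also give our own proof for $N=3$. Thus, neither Volkov's theorem nor any of the uniqueness theorems above is used. We do not determine the optimal exponent.

The estimate is reduced to a maximum principle for the \emph{difference} of the heights of two almost isometric concave graphs. This reduction adapts Sen'kin's idea of comparing distances from two suitable base points, see \cite{Sen} and \cite[Lemma~1]{Bor1}. For $N=3$, we replace the almost isometry by a conformal map and compare the total turning of level curves, in the spirit of Pogorelov's comparison of isometric regions. For $N\ge4$, the main observation concerns the \emph{sum} of the heights. The horizontal projections of its level sets are convex and almost isometric, so that they form an instance of the same problem in $\R^{N-1}$. A lemma on normal vectors allows us to make these level sets closed, even near sharp edges and corners. The averaged hypersurface is never needed.

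The article is organized as follows. Section~\ref{sec:setting} contains the main result, and Section~\ref{sec:prelim} collects tools. The maximum principle is proved in Sections~\ref{sec:three}--\ref{sec:higher}, and the main result is deduced in Section~\ref{sec:closed}. We close with examples in Section~\ref{sec:examples}.

\medskip
\noindent\textbf{Notation:} We set $n\coloneqq N-1$ and write $x=(\Pi x,h(x))\in\R^n\times\R$. The number $h(x)=\e\cdot x$ is the height of $x$, where $\e$ is the vertical unit vector. By $B_s$ we denote the closed ball of radius $s$ about $0$ in $\R^n$. Rigid motions may reverse the orientation, and normals are outer unit normals of supporting hyperplanes. For $i\in\{1,2\}$ we let $i'\coloneqq3-i$. Constants $C$ depend only on $N$.

\section{The setting}\label{sec:setting}
\subsection{Almost isometries}
A convex body is a compact convex set with nonempty interior. Let $K_1,K_2\subset\R^N$ be convex bodies with boundaries $\Sigma_i$ and intrinsic metrics $d_i$, see \eqref{intrinsic}. Elements of a relation $\Rel\subset\Sigma_1\times\Sigma_2$ are written as $z=(z_1,z_2)$, and $z_1,z_2$ are called \emph{partners}. We say that $\Rel$ is a \emph{correspondence} if every point of $\Sigma_1$ and of $\Sigma_2$ has a partner. The intrinsic and the extrinsic distortion are
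\[
\dis\Rel\coloneqq\sup_{x,y\in\Rel}|d_1(x_1,y_1)-d_2(x_2,y_2)|,\qquad
\ext\Rel\coloneqq\sup_{x,y\in\Rel}\big||x_1-y_1|-|x_2-y_2|\big|.
\]
In the classical formulation of the problem, $\Rel$ is the graph of a homeomorphism.

\subsection{Main result}
\begin{theorem}[Stability of convex hypersurfaces]\label{main}
For every $N\ge3$ there exist $C,\alpha>0$ with the following property. Let $K_1,K_2\subset\R^N$ be convex bodies of diameter at most $1$, and let $\Rel$ be a correspondence between their boundaries with $\dis\Rel\le\eps$. Then there is a rigid motion $R$ such that
\[
|Rz_1-z_2|\le C\eps^\alpha\qquad\text{for all }z\in\Rel.
\]
\end{theorem}

Other diameters are covered by scaling. In terms of the Hausdorff and Gromov--Hausdorff distances, the theorem gives
\[
\min_R d_H(RK_1,K_2)\le C\,d_{GH}\big((\Sigma_1,d_1),(\Sigma_2,d_2)\big)^\alpha .
\]
For $\eps=0$ one recovers the Euclidean uniqueness theorems of Pogorelov, Sen'kin, and Borisenko.

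\section{Preliminaries}\label{sec:prelim}
\subsection{Orders of magnitude}
We recall a result of Alestalo, Trotsenko, and V\"ais\"al\"a \cite{ATV}.

\begin{lemma}[Isometric approximation]\label{ATV}
Let $\Rel\subset\R^N\times\R^N$ have a first projection of diameter at most $1$, and let $\ext\Rel\le\delta\le1$. Then there is a rigid motion $R$ with $|Rz_1-z_2|\le C\sqrt\delta$ on $\Rel$.
\end{lemma}

It therefore suffices to prove $\ext\Rel\le C\eps^\alpha$. From now on we fix $N\ge3$. If $N\ge4$, we assume that Theorem~\ref{main} holds in $\R^{N-1}$. Suppose that the estimate fails. Then for each $j\in\mathbb N$ there are bodies, a correspondence $\Rel_j$, and $\eps_j>0$ with $\dis\Rel_j\le\eps_j$ and $1\ge\ext\Rel_j>j\eps_j^{1/j}$. We may take $\Rel_j$ closed. With $\mu_j\coloneqq\eps_j^{1/j}\to0$, we get
\begin{equation}\label{counter}
\dis\Rel_j\le\mu_j^{\,j},\qquad \ext\Rel_j\ge\mu_j .
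\end{equation}

All objects below depend on $j$. We suppress this index, and inequalities are meant for large $j$. A quantity $a$ is called
\begin{itemize}
\item \emph{negligible} if $|a|\le\mu^k$ for every fixed $k$,
\item \emph{substantial} if $a\ge\mu^k$ for some fixed $k$,
\item \emph{moderate} if $|a|\le\mu^{-k}$ for some fixed $k$.
\end{itemize}
We write $a\approx b$ if $|a-b|$ is negligible, and $a\preceq b$ or $b\succeq a$ if $a\le b$ up to a negligible additive error.

Positive powers and moderate multiples of negligible quantities are negligible. A nonnegative quantity which is not negligible is substantial along a subsequence, and we pass to subsequences without mention. Negligible errors are uniform in the points under consideration, because we can select an almost worst point for each $j$. Finally, if $f(\mu^k)$ is negligible for every large fixed $k$, then $f(\beta)$ is negligible for some negligible $\beta>0$. To see this, let $k$ tend to infinity sufficiently slowly with $j$.

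To contradict \eqref{counter}, we have to show that $\dis\Rel\approx0$ implies $\ext\Rel\approx0$.

\subsection{Exterior curves and normals}
Let $K$ be a convex body or the subgraph of a concave function on $\R^n$. Let $\Sigma=\partial K$, and let $\pi$ be the nearest point projection onto $K$. A curve is \emph{exterior} if it avoids the interior of $K$. The vectors $\pi x-\pi y$ and $(x-\pi x)-(y-\pi y)$ have a nonnegative scalar product. Summing over partitions, we see that the length $\ell$ of an exterior curve from $x$ to $y$ satisfies
\begin{equation}\label{BF}
\ell^2\ge d(\pi x,\pi y)^2+\big(\dist(x,K)-\dist(y,K)\big)^2 .
\end{equation}
This is a form of the Busemann--Feller lemma.

If $0\in\Sigma$, we denote by $\Sigma(\sigma)$ the closed intrinsic ball of radius $\sigma$ about $0$, and by $\Nor(\sigma)$ the set of normals at its points. The next lemma provides a direction which is transversal to $\Sigma$ on one scale and almost normal at $0$ on a much finer scale.

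\begin{lemma}[Choice of a direction]\label{direction}
Let $\sigma_0>\sigma_1>\dots>0$. Assume that $v\cdot\nu\ge\gamma>0$ for all $\nu\in\Nor(\sigma_0)$, where $|v|\le1$. Then for all but at most $N$ indices $l$ there is a unit vector $a$ with
\[
a\cdot\nu\ge\gamma^2/2\quad\text{for }\nu\in\Nor(\sigma_l),\qquad a\cdot x\le\sigma_{l+1}/\gamma\quad\text{for }x\in K.
\]
\end{lemma}

\begin{proof}
Let $Q_l\coloneqq\conv\Nor(\sigma_l)$. Call $l$ bad if there is $b_l\in Q_l$ with $b_l\cdot a\le\gamma^2/2$ for all $a\in Q_{l+1}$. Suppose that $N+1$ indices are bad. A linear dependence gives
\[
b\coloneqq\sum_{l\in I}\lambda_lb_l=\sum_{l\in J}\lambda_lb_l,
\]
with disjoint $I,J$ and coefficients $\lambda_l\ge0$, not all zero. Let $\Lambda$ be the larger of the two sums of coefficients. Then $|b|\ge v\cdot b\ge\gamma\Lambda$, whereas the scalar product of the two representations gives $|b|^2\le\gamma^2\Lambda^2/2$. This is a contradiction.

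If $l$ is not bad, the minimax theorem yields $a\in Q_{l+1}$ with $a\cdot b\ge\gamma^2/2$ for all $b\in Q_l$. We have $\gamma\le|a|\le1$ and $a\cdot x\le\sigma_{l+1}$ on $K$, so it remains to normalize $a$.
\end{proof}

\subsection{Graph pairs}
\begin{definition}[Graph pair]
Let $\vr$ be substantial with $\vr\to0$. A \emph{graph pair of size $\vr$} consists of the graphs $S_i$ of two concave $\vr^{-1}$-Lipschitz functions $u_i\colon\R^n\to\R$ with $u_i(0)=0$, and of a relation $\Rel\subset S_1\times S_2$. We require that $(0,0)\in\Rel$, that $\dis\Rel\approx0$, and that every point of $S_1(\vr)$ and $S_2(\vr)$ has a partner. For $z\in\Rel$ we set
\[
\|z\|\coloneqq d_1(0,z_1),\qquad m(z)\coloneqq h(z_1)+h(z_2),\qquad w(z)\coloneqq h(z_1)-h(z_2).
\]
\end{definition}

On $S_i$ we have $|\Pi(x-y)|\le|x-y|\le d_i(x,y)\le2\vr^{-1}|\Pi(x-y)|$. As $\vr\to0$, any fixed constant is absorbed by a further power of $\vr$. Graph pairs arise as follows.

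\begin{lemma}[Localization]\label{localize}
Let $\Sigma_1,\Sigma_2$ be convex hypersurfaces through $0$, and let $\sigma\to0$ be substantial. Let $\Rel\ni(0,0)$ be a relation with $\dis\Rel\approx0$ in which all points of $\Sigma_i(\sigma)$ have partners. Suppose that unit vectors $v_i$ satisfy $v_i\cdot\nu\ge\gamma\ge\sigma$ for $\nu\in\Nor_i(\sigma)$. Then, after rotating $v_i$ into $\e$, the restriction of $\Rel$ to $\Sigma_1(\sigma/3)\times\Sigma_2(\sigma/3)$ belongs to a graph pair of size $\sigma/4$. Intrinsic distances are unchanged, and $|z_1|\ge\gamma\|z\|$.
\end{lemma}

\begin{proof}
The intersection of the supporting half-spaces at the points of $\Sigma_i(\sigma)$ is the subgraph of a concave function with Lipschitz constant at most $(\gamma^{-2}-1)^{1/2}$. Its graph $S_i$ contains $\Sigma_i(\sigma)$. By invariance of domain, the open intrinsic $\sigma$-ball of $\Sigma_i$ is open in $S_i$. Hence the curves of length less than $\sigma$ starting at $0$ are the same on both hypersurfaces, and the claims follow.
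\end{proof}

In the next two lemmas we fix a graph pair of size $\vr$ and put $U\coloneqq B_{\vr^3}$.

\begin{lemma}[Lipschitz representatives]\label{maps}
There are maps $F_i$ from the part of $S_i$ over $U$ into $S_{i'}$ such that $F_i(z_i)\approx z_{i'}$ for $z\in\Rel$. They increase the lengths of curves at most by a factor $1+\eta$ with $\eta\approx0$.
\end{lemma}

\begin{proof}
Let $\eps>0$ be a negligible bound for $\dis\Rel$. Choose a maximal $\sqrt\eps$-separated set in the part of $S_i$ over $U$, and a partner for each of its points. This defines a $(1+\sqrt\eps)$-Lipschitz map into $\R^N$. Convex hypersurfaces have nonnegative Alexandrov curvature \cite{AKP}, and Lipschitz maps from subsets of such spaces into $\R^N$ extend with the same constant \cite[Theorem~A]{LS}. The extension $\tilde F_i$ satisfies $\tilde F_i(z_i)\approx z_{i'}$ over $U$. After a negligible upward shift its values there lie above $S_{i'}$, and we compose with the nearest point projection.
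\end{proof}

We set $\Phi_i(\xi)\coloneqq\Pi F_i(\xi,u_i(\xi))$ for $\xi\in U$. These maps are $2\vr^{-1}$-Lipschitz and satisfy
\begin{equation}\label{inverse}
\Phi_i(0)\approx0,\qquad \Phi_{i'}(\Phi_i(\xi))\approx\xi\quad\text{for }\xi\in B_{\vr^5}.
\end{equation}
The following is an approximate version of Liberman's lemma, cf.\ \cite{Pog}.

\begin{lemma}[Concavity along almost shortest paths]\label{liberman}
Let $x,y,z\in S_i(1)$ and $\tau\in[0,1]$ satisfy $d_i(x,z)\approx\tau d_i(x,y)$ and $d_i(z,y)\approx(1-\tau)d_i(x,y)$. Then $h(z)\succeq(1-\tau)h(x)+\tau h(y)$.
\end{lemma}

\begin{proof}
Join $x$ to $z$ and $z$ to $y$ by shortest paths, and parametrize the resulting curve on $[0,1]$ with constant speed $\ell\approx d_i(x,y)$. Let $f$ be its height, and let $g$ be the affine function with the same boundary values. Replacing $f$ by $\max\{f,g\}$ gives an exterior curve. By \eqref{BF} and the Cauchy--Schwarz inequality,
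\[
d_i(x,y)^2\le\ell^2-\int_{\{f<g\}}(\dot f^2-\dot g^2)=\ell^2-\int_{\{f<g\}}(\dot f-\dot g)^2\le\ell^2-\max(g-f)_+^2 .
\]
Thus $f\succeq g$. The curve passes through $z$ at a time $\tau'$ with $\ell\tau'\approx\ell\tau$, and hence $g(\tau')\approx g(\tau)$.
\end{proof}

The next two sections are devoted to the following statement.

\begin{theorem}[Maximum principle]\label{MP}
There is $k=k(N)$ such that no graph pair of size $\vr$ satisfies
\begin{equation}\label{violation}
w(z)\le\vr^k-\vr\|z\|^2\qquad\text{for all }z\in\Rel\text{ with }\|z\|\le\vr.
\end{equation}
\end{theorem}

\section{The maximum principle for surfaces}\label{sec:three}
Let $N=3$, and fix a graph pair of size $\vr$. Only its part over $U$ will be used. We may assume that $u_1,u_2$ are smooth. Indeed, mollifying $u_i$ on a negligible scale and restoring $u_i(0)=0$ changes heights negligibly. The same holds for distances, by \eqref{BF} applied to vertically shifted curves.

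Thus, $S_i$ is a complete smooth surface, oriented by its upper normal, with Gauss curvature $\mathcal K_i\ge0$ of total mass at most $2\pi$. Being bi-Lipschitz to the plane, it is conformally equivalent to $\mathbb C$. Given $p\ge100$, we consider the nested annuli
\[
A_i^l\coloneqq\{x\in S_i\colon\vr^{(21-l)p}\le|\Pi x|\le\vr^{lp}\},\qquad l=1,\dots,6.
\]

\begin{proposition}[Conformal replacement]\label{conformal}
After possibly reflecting $S_2$ in a vertical plane, there are $p\in\{100,100^2,\dots,100^7\}$ and an injective holomorphic map $G\colon A_1^5\to S_2$ with $G\approx F_1$. Let $e^\phi$ be its stretch factor. Then there is a negligible regular value $\eta>0$ of $|\phi|$ such that, within $A_1^6$,
\begin{equation}\label{phismall}
\operatorname{area}\{|\phi|\ge\eta\}\approx0,\qquad\operatorname{length}\{|\phi|=\eta\}\approx0,\qquad\int_{\{|\phi|<\eta\}}|\nabla\phi|^2\approx0 .
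\end{equation}
\end{proposition}

\begin{proof}
We first show that $F_1$ is almost conformal. Then we choose a coordinate on $S_2$, correct $F_1$ in this coordinate, and estimate $\phi$.

\emph{Step 1 (Almost conformality):} By \eqref{inverse} and the product formula for the degree, the restrictions of $\Phi_1,\Phi_2$ to $B_{\vr^5}$ have the same degree $\pm1$ over $B_{\vr^7}$. After a reflection it equals $1$. Let $0\le\theta\le1$ be a function on $S_1$ with moderate Lipschitz constant and support over $B_{\vr^{10}}$. The Jacobians satisfy $J_{F_i}\preceq1$, so the change of variables formula gives
\[
\int_{S_1}\theta=\int_{S_2}(\theta\circ F_2)J_{F_2}\preceq\int_{S_2}\theta\circ F_2=\int_{S_1}(\theta\circ F_2\circ F_1)J_{F_1}\approx\int_{S_1}\theta J_{F_1}\preceq\int_{S_1}\theta .
\]
Hence all these integrals agree up to negligible errors. Since $|\partial F_1|+|\bar\partial F_1|\preceq1$ and $J_{F_1}=|\partial F_1|^2-|\bar\partial F_1|^2$, we obtain
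\begin{equation}\label{area}
\int_{S_2}\theta\circ F_2\approx\int_{S_1}\theta,\qquad\int_{S_1}\theta\,|\bar\partial F_1|^2\approx0 .
\end{equation}

\emph{Step 2 (A cylindrical coordinate):} Let $\zeta\colon S_2\setminus\{0\}\to\mathbb C/2\pi\mathrm i\mathbb Z$ be the logarithm of a biholomorphic map $S_2\to\mathbb C$ which sends $0$ to $0$. Let $D(s)$ be the part of $S_2$ over $B_s$. By convexity, the area of $S_2$ in an ambient ball of radius $s$ is at most $4\pi s^2$. A logarithmic cut-off in $|x|$ therefore shows that the rings $D(\vr^{20p})\setminus D(\vr^{100p})$, $p=1,100,\dots,100^6$, have capacity at most $C/|\log\vr|\to0$. By Teichm\"uller's modulus theorem \cite[Chapter~4]{Ahl}, the values of $\operatorname{Re}\zeta$ outside $D(\vr^{20p})$ exceed those on $D(\vr^{100p})$ by at least $10$.

For $p=100,\dots,100^7$, let $Z_p\subset S_2$ be the set where $\operatorname{Re}\zeta$ is within $2$ of its range on $A_2^1$. These seven sets are disjoint and contained in $D(\vr^{20})$, whose area is at most $1$. We fix $p$ such that $Z_p$ has total curvature at most $1$.

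Write the metric of $S_2$ as $e^{2\chi}|\mathrm d\zeta|^2$, so that $-\Delta\chi=\mathcal K_2e^{2\chi}$. On a disc of radius $2$ centered in $\zeta(A_2^1)$, decompose $\chi=\chi_0+\chi_1$, where $\chi_1$ is harmonic and $\chi_0\ge0$ vanishes on the boundary. As $\|\Delta\chi_0\|_{L^1}\le1$, the Brezis--Merle inequality \cite[Theorem~1]{BM} gives $\int e^{4\chi_0}\le C$. The function $e^{2\chi_1}$ is subharmonic with integral at most $1$, hence at most $C$ on the concentric unit disc. Thus $e^\chi$ is bounded in $L^4$ there. By Morrey's inequality,
\begin{equation}\label{holder}
|\zeta^{-1}(a)-\zeta^{-1}(b)|\le C|a-b|^{1/2}\qquad\text{for }a\in\zeta(A_2^1),\ |a-b|\le1.
\end{equation}

Each level curve of $\operatorname{Re}\zeta$ which meets $A_2^1$ surrounds $0$ and so has length at least $\vr^{20p}$. The Cauchy--Schwarz inequality and the area bound show that the oscillation of $\operatorname{Re}\zeta$ on $A_2^1$ is at most $2\pi\vr^{-40p}$. In nonnegative curvature, the gradient of a harmonic function at the center of a ball is at most $C$ times its oscillation divided by the radius \cite{CY}. Therefore, $|\mathrm d\zeta|$ is moderate on $A_2^2$.

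\emph{Step 3 (Construction of $G$):} We have $F_1(A_1^3)\subset A_2^2$. Thus, on $A_1^3$ the map $\zeta\circ F_1$ has a moderate gradient, and $\|\bar\partial(\zeta\circ F_1)\|_{L^2}\approx0$ by \eqref{area}. The Cauchy transform on $S_1\cong\mathbb C$ yields a continuous function $\psi$ with $\bar\partial\psi=1_{A_1^3}\bar\partial(\zeta\circ F_1)$ and $\|\mathrm d\psi\|_{L^2}\le C\|\bar\partial\psi\|_{L^2}$. We regard $\psi$ as a function of $\xi=\Pi x$. After subtracting a constant, $\|\psi\|_{W^{1,2}(B_1)}\le s^2$ for a negligible $s>0$.

By Fubini's theorem, each point of $\Pi A_1^4$ is the center of a circle of radius between $s$ and $2s$ on which $|\psi|\le Cs$. On the enclosed disc, $\zeta\circ F_1$ has negligible oscillation, and $\hat\zeta\coloneqq\zeta\circ F_1-\psi$ is holomorphic. The maximum modulus principle gives $\hat\zeta\approx\zeta\circ F_1$ on $A_1^4$. By \eqref{holder}, the holomorphic map $G\coloneqq\zeta^{-1}\circ\hat\zeta$ satisfies $G\approx F_1$ on $A_1^4$.

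For $x\in A_1^5$, all preimages of $G(x)$ under $G$ or $F_1$ are negligibly close to $x$. On a small disc of substantial radius about $x$, the degree of $G$ over $G(x)$ therefore equals that of $F_1$, which is $1$. By the argument principle, $G$ is injective on $A_1^5$ with nonvanishing derivative.

\emph{Step 4 (The stretch factor):} Let $\theta$ be as in Step~1, with support in $A_1^5$ and $\theta=1$ on $A_1^6$. Injectivity of $G$ and \eqref{area} give
\[
\int\theta e^{2\phi}\approx\int_{A_1^5}(\theta\circ F_2\circ G)e^{2\phi}\le\int_{S_2}\theta\circ F_2\approx\int\theta.
\]
The functions $f\coloneqq d_2(0,G(\cdot))$ and $f_1\coloneqq d_1(0,\cdot)$ satisfy $|\nabla f|\le e^\phi$ and $|f-f_1|\le\delta$ for some $\delta\approx0$. We test the Laplacian comparison inequality $\Delta f_1\le1/f_1$ with $\theta(f-f_1+\delta)\ge0$. This yields $\int\theta\nabla(f-f_1)\cdot\nabla f_1\succeq0$, and so $\int\theta e^\phi\succeq\int\theta$. Consequently,
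\begin{equation}\label{L2}
\int\theta(e^\phi-1)^2\le\eta_0^{10}\qquad\text{for a negligible }\eta_0>0.
\end{equation}

Moreover, $-\Delta\phi=(\mathcal K_2\circ G)e^{2\phi}-\mathcal K_1$ has $L^1$-norm at most $4\pi$. We test this equation with $\theta^2b(\phi)$, where $b(t)=e^t/(1+e^t)$. As $b^2/b'=e^t$, Young's inequality gives
\[
\int\theta^2b'(\phi)|\nabla\phi|^2\le8\pi+4\int|\nabla\theta|^2e^\phi .
\]
So $\int_{\{|\phi|\le1\}}\theta^2|\nabla\phi|^2$ is moderate. By \eqref{L2}, the set $\{|\phi|\ge\eta_0\}\cap A_1^6$ has area at most $4\eta_0^8$. The coarea formula now provides a regular value $\eta\in[\eta_0,2\eta_0]$ with the first two properties in \eqref{phismall}. For the third, we test with $\theta^2b_\eta(\phi)$. Here $b_\eta$ is odd and continuous, with $b_\eta(t)=t$ on $[0,\eta]$, affine on $[\eta,1]$, and zero beyond $1$. All terms other than $\int_{\{|\phi|<\eta\}}\theta^2|\nabla\phi|^2$ are bounded by a moderate multiple of $\eta$.
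\end{proof}

\begin{proof}[Proof of Theorem~\ref{MP} for $N=3$]
Assume \eqref{violation} with $k=10^{16}$, and let $p,G,\phi,\eta$ be as in Proposition~\ref{conformal}.

\emph{Step 1 (Level curves):} Set $W\coloneqq h-h\circ G$ on $A_1^6$, so that $W(z_1)\approx w(z)$, and let $\tau\coloneqq\vr^{14p}$. On the inner boundary of $A_1^6$ we have $W>-\tau$. On the outer boundary, \eqref{violation} gives $W<-2\tau$. Let $J$ be the set of regular values of $W$ in $[-2\tau,-\tau]$ which are not attained on $\{|\phi|=\eta\}$. As $|\nabla W|\le3$ where $|\phi|\le\eta$, \eqref{phismall} implies $|J|\ge\tau/2$.

For $t\in J$, let $\Gamma_t$ be the outermost component of $\{W=t\}$ which surrounds $0$. By \eqref{phismall}, we have $|\phi|<\eta$ over some radial segment crossing the annulus. As $\Gamma_t$ meets this segment, $|\phi|<\eta$ on $\Gamma_t$.

\emph{Step 2 (Total turning):} Parametrize $\Gamma_t$ by arc length, and use the same parameter on $G(\Gamma_t)$. Let $T_1,T_2$ be the unit tangents of these curves, $\nu_i$ the surface normals, and $E_i\coloneqq\nu_i\times T_i$. We orient $\Gamma_t$ so that $E_1$ points along $\nabla W$. Then
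\[
\dot T_i=\kappa_iE_i-q_i\nu_i,\qquad q_i\ge0,\qquad|\kappa_1-\kappa_2|\le|\nabla\phi|,
\]
by convexity and by the conformal transformation rule for geodesic curvature. Write
\[
\e=\sin\beta_i\,T_i+\cos\beta_i\,(\sin\gamma_i\,E_i+\cos\gamma_i\,\nu_i),\qquad|\beta_i|,|\gamma_i|<\pi/2,
\]
where $\cos\beta_i\cos\gamma_i\ge\vr/2$. Let $\vartheta_i$ be the polar angle of $\Pi T_i$. Computing $\e\cdot(T_i\times\dot T_i)$ and $\e\cdot\dot T_i$, we get
\begin{equation}\label{frame}
\dot\vartheta_i\cos\beta_i=\kappa_i\cos\gamma_i+q_i\sin\gamma_i,\qquad\dot\beta_i=\kappa_i\sin\gamma_i-q_i\cos\gamma_i .
\end{equation}
With $\gamma_\pm\coloneqq(\gamma_1\pm\gamma_2)/2$, it follows that
\begin{equation}\label{twist}
(\dot\vartheta_1\cos\beta_1-\dot\vartheta_2\cos\beta_2)\cos\gamma_++(\dot\beta_1-\dot\beta_2)\sin\gamma_+=(\kappa_1-\kappa_2)\cos\gamma_-+(q_1+q_2)\sin\gamma_- .
\end{equation}
The derivatives of $W$ along $T_1$ and $E_1$ give
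\begin{equation}\label{dW}
\sin\beta_1=e^\phi\sin\beta_2,\qquad|\nabla W|=\cos\beta_1\sin\gamma_1-e^\phi\cos\beta_2\sin\gamma_2 .
\end{equation}

Let $M$ denote moderate constants, and set $\mathcal E\coloneqq|\nabla\phi|+\eta(|\kappa_1|+q_1+q_2)$. The first identity in \eqref{dW}, its derivative, and \eqref{frame} yield $|\beta_1-\beta_2|\le M\eta$ and $|\dot\beta_1-\dot\beta_2|\le M\mathcal E$. The second identity shows that $|\nabla W|$ differs from $2\cos\beta_1\cos\gamma_+\sin\gamma_-$ by at most $M\eta$. Inserting this in \eqref{twist}, we find
\[
\dot\vartheta_1-\dot\vartheta_2\ge\frac{(q_1+q_2)|\nabla W|}{2\cos^2\beta_1\cos^2\gamma_+}-M\mathcal E\ge\tfrac12q_1|\nabla W|-M\mathcal E .
\]
The curves $\Pi\Gamma_t$ and $\Pi G(\Gamma_t)$ are simple. They wind around $0$ in the same sense, since $G\approx F_1$ and $\Phi_1$ has degree one. Hence the left-hand side has integral zero. With $\Lambda\coloneqq\bigcup_{t\in J}\Gamma_t$, the coarea formula gives
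\begin{equation}\label{energy}
\int_\Lambda q_1|\nabla W|^2\le M\int_\Lambda\mathcal E|\nabla W|\approx0 .
\end{equation}
To justify the last step, differentiate the first identity in \eqref{dW} and use \eqref{frame}. This gives $|\kappa_1||\nabla W|\le C(q_1+q_2+|\nabla\phi|)$. Moreover, $\int_\Lambda|\nabla\phi|\approx0$ by \eqref{phismall}. Finally, $\int_\Lambda q_i$ is bounded by $C$ times the total mean curvature of $S_i$ over $U$, which is moderate.

\emph{Step 3 (Conclusion):} Let $\Omega_t\subset\R^2$ be the domain enclosed by $\Pi\Gamma_t$, and let $\psi\coloneqq\int_J1_{\Omega_t}\,\mathrm dt$. By the coarea formula, $\psi$ is Lipschitz, with $\mathrm d\psi=\pm\mathrm dW$ a.e.\ on $\Pi\Lambda$ and $\mathrm d\psi=0$ a.e.\ elsewhere. It is supported in $B_1$, and $\psi\ge\tau/2$ on $B_s$ for $s\coloneqq\vr^{15p}$.

The matrix field $P\coloneqq-\operatorname{cof}\nabla^2u_1$ is positive semidefinite and divergence-free. On $\Pi\Lambda$, the quantity $P\nabla\psi\cdot\nabla\psi$ is bounded by a moderate multiple of $q_1|\nabla W|^2$. Since $\tr P=\operatorname{div}(P\xi)$, we have
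\[
\int\psi^2\tr P=-2\int\psi\,P\xi\cdot\nabla\psi\le2\Big(\int\psi^2\tr P\Big)^{1/2}\Big(\int P\nabla\psi\cdot\nabla\psi\Big)^{1/2}.
\]
Thus, \eqref{energy} yields $\int_{B_s}|\Delta u_1|\approx0$. The mean of $-u_1$ over $\partial B_s$ equals
\[
\int_0^s\frac1{2\pi r}\int_{B_r}|\Delta u_1|\,\mathrm d\xi\,\mathrm dr.
\]
The integrand in $r$ is also bounded by $\vr^{-1}$, so this mean is negligible. Hence $u_1(\xi)+u_1(-\xi)\approx0$ for some $\xi$ with $|\xi|=s$. By concavity, $u_1$ is negligibly close to a linear function on $[-\xi,\xi]$.

Choose $x,y\in\Rel$ with $\Pi x_1=\xi=-\Pi y_1$. By \eqref{BF}, $d_1(0,x_1)\approx d_1(0,y_1)\approx\frac12d_1(x_1,y_1)$. Lemma~\ref{liberman} on $S_2$ gives $h(x_2)+h(y_2)\preceq0$, and so $w(x)+w(y)\succeq0$. However, \eqref{violation} gives $w(x)+w(y)\le2\vr^k-2\vr s^2\le-\vr s^2$, a contradiction.
\end{proof}

\section{The maximum principle in higher dimensions}\label{sec:higher}
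Let $N\ge4$. For a graph pair of size $\vr$, we define
\[
m_i(\xi)\coloneqq u_i(\xi)+h\big(F_i(\xi,u_i(\xi))\big)\quad\text{for }\xi\in U,\qquad m^*\coloneqq\sup_{\|z\|\le\vr}m(z)\ge0 .
\]
The functions $m_i$ are $3\vr^{-1}$-Lipschitz. They satisfy $m_i(\Pi z_i)\approx m(z)$, and $m_{i'}\circ\Phi_i\approx m_i$ on $B_{\vr^5}$. The reduction of the dimension rests on the following comparison.

\begin{lemma}[Curves in sublevel sets]\label{sublevel}
Let $\xi,\xi'\in B_{\vr^6}$ satisfy $m_i(\xi)\approx m_i(\xi')\approx t$. Suppose that they are joined by a curve of length $\ell\le\vr^6$ on which $m_i\preceq t$. Then $\Phi_i(\xi)$ and $\Phi_i(\xi')$ are joined by a curve of length $\ell'\preceq\ell$ on which $m_{i'}\preceq t$. If the first curve is a segment on which $m_i$ takes the value $t-\beta$, then $\ell'\preceq\ell-\beta^2/2$.
\end{lemma}

\begin{proof}
Let $t'\approx t$ be the maximum of $m_i$ on the given curve. Let $c$ be a shortest curve from $\xi$ to $\xi'$ in $\{m_i\le t'\}$, parametrized by arc length. It stays in $B_{2\vr^6}$. Put $f\coloneqq u_i\circ c$ and $g\coloneqq m_i\circ c-t'\le0$. By Lemma~\ref{maps}, the speed $V$ of $\Phi_i\circ c$ satisfies $V^2+(\dot g-\dot f)^2\preceq1+\dot f^2$. Therefore,
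\[
V\le\tfrac12(1+V^2)\preceq1+\dot f\dot g-\tfrac12\dot g^2 .
\]
We have $\dot g=0$ a.e.\ on $\{g=0\}$. On each component of $\{g<0\}$, the curve $c$ is straight and $f$ is concave. There,
\[
\int\dot f\dot g=[\dot fg]-\int g\,\mathrm d\dot f\le[\dot fg].
\]
The boundary terms vanish, except at the two ends of $c$, where they are negligible. Hence $\Phi_i\circ c$ has length $\ell'\preceq\ell-\frac12\int\dot g^2$. If the given curve is a segment, it coincides with $c$, and $\int\dot g^2\succeq\beta^2$.
\end{proof}

\begin{proposition}[Rigidity of level sets]\label{level}
Suppose that $m(z)\le\vr^{15}-\vr\|z\|^2$ for $\|z\|\le\vr$. Let $t\ge-\vr^{15}$ be such that $m^*-t$ is substantial. Then $|x_1-y_1|\approx|x_2-y_2|$ for all $x,y\in\Rel$ with $\|x\|,\|y\|\le\vr$ and $m(x)=m(y)=t$.
\end{proposition}

\begin{proof}
By assumption, $\{m_i\ge-2\vr^{15}\}\subset B_{2\vr^7}$ and $\max m_i\approx m^*$. Let $C_i(s)\coloneqq\conv\{m_i\ge s\}$ and $C_i\coloneqq C_i(t)$. The set $C_i$ contains a ball of substantial radius about a maximum point of $m_i$. We show that $\partial C_1$ and $\partial C_2$ approximate the level set and are almost isometric.

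\emph{Step 1 (Convexity):} Let $s\ge-2\vr^{15}$. Suppose that $m_i\ge s$ at the ends of a segment, and that $m_i=s-\beta<s$ at one of its points. Passing to a subsegment of length $\ell$, we may assume that $m_i=s$ at the ends and $m_i\le s$ in between. We apply Lemma~\ref{sublevel} to this segment, and then to the resulting curve. By \eqref{inverse}, the final curve has almost the same ends as the segment. Hence $\ell\preceq\ell-\beta^2/2$, that is, $\beta\approx0$. By Carath\'eodory's theorem, there is a negligible $\eta>0$ with
\begin{equation}\label{quasi}
m_i\ge s-\eta\quad\text{on }C_i(s)\qquad\text{for all }s\ge t .
\end{equation}
Points with $m_i>t$ are interior to $C_i$. Thus, $m_i\approx t$ on $\partial C_i$.

\emph{Step 2 (Position of the level set):} Conversely, we claim that $m_i(\xi)\approx t$ implies $\dist(\xi,\partial C_i)\approx0$. Start at any point with $m_i\succeq t$, and follow a shortest path on $S_i$ towards a maximum point of $m_i$. Lemma~\ref{liberman}, applied on both graphs, gives $m_i\succeq t+\tau(m^*-t)$ after the fraction $\tau$ of the path. For any given $t'\approx t$, we therefore reach $\{m_i\ge t'\}$ within a negligible distance.

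Taking $t'=t$ shows that $\dist(\xi,C_i)\approx0$. Now take $t'=\max\{t,m_i(\xi)\}+2\eta$. Then $C_i$ lies in a negligible neighborhood of the convex set $C_i(t')$, which does not contain $\xi$ by \eqref{quasi}. Separating $\xi$ from $C_i(t')$ by a hyperplane proves the claim.

\emph{Step 3 (Almost isometry):} By Steps~1--2 and \eqref{inverse}, there is a negligible $\eta'$ such that the pairs $(\xi_1,\xi_2)\in\partial C_1\times\partial C_2$ with $|\Phi_1(\xi_1)-\xi_2|\le\eta'$ form a correspondence. A shortest path on $\partial C_i$ has length $\ell\le2\pi\vr^7$. By Lemma~\ref{sublevel}, the partners of its ends are joined by a curve of length $\preceq\ell$ on which $m_{i'}\preceq t$.

By \eqref{quasi} and Step~2, each point of this curve is outside $C_{i'}$ or negligibly close to $\partial C_{i'}$. Since $C_{i'}$ contains a ball of substantial radius, a dilation about its center by a factor $\approx1$ makes the curve exterior. We reconnect the ends by radial segments and apply \eqref{BF}. As this works for $i=1,2$, the correspondence has negligible intrinsic distortion.

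\emph{Step 4 (Induction):} By Theorem~\ref{main} in $\R^n$, the extrinsic distortion is negligible as well. With Step~2, we get $|\Pi(x_1-y_1)|\approx|\Pi(x_2-y_2)|$. Finally, $m(x)=m(y)$ means that $h(x_1-y_1)=-h(x_2-y_2)$.
\end{proof}

\begin{proposition}[Rigidity of caps]\label{cap}
Suppose that $m(z)\le\vr^{16}-\vr\|z\|^2$ for $\|z\|\le\vr$. Then there is a rigid motion $R$ with $Rz_1\approx z_2$ for all $z\in\Rel$ with $\|z\|\le\vr^{18}$.
\end{proposition}

\begin{proof}
We consider only elements with $\|z\|\le\vr$, and prove the assertion on the larger set $\{m\ge-\vr^{17}\}$. Fix a substantial $\beta\le\vr^{20}$. For $t\in[-\vr^{17},m^*-\beta]$, let $\mathcal B_t\coloneqq\{z\in\Rel\colon|m(z)-t|\le\beta^5\}$.

\emph{Step 1 (Tilting):} We claim that
\begin{equation}\label{far}
|x_1-y_1|\approx|x_2-y_2|\qquad\text{for }x,y\in\mathcal B_t\text{ with }|\Pi(x_1-y_1)|\ge\beta^3 .
\end{equation}
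Rotate $S_1$ by an angle $\vartheta\in[-\beta,\beta]$ in the plane spanned by $\e$ and $\Pi(x_1-y_1)$. This changes $m$ by at most $\beta\vr$. The result is a graph pair of size $\vr/2$ which satisfies the hypothesis of Proposition~\ref{level}. The difference $m(x)-m(y)$ changes by
\[
\sin\vartheta\,|\Pi(x_1-y_1)|-(1-\cos\vartheta)\,h(x_1-y_1).
\]
This is at least $\beta^4/2$ for $\vartheta=\beta$ and at most $-\beta^4/2$ for $\vartheta=-\beta$. For some $\vartheta$, the elements $x$ and $y$ thus lie on the same level, which is at least $\beta/2$ below the supremum. Proposition~\ref{level} gives \eqref{far}.

\emph{Step 2 (Rigidity of a band):} Let $x,y\in\mathcal B_t$ be arbitrary, and let $\xi^*$ maximize $m_1$. Every $z\in\mathcal B_t$ satisfies $|\Pi z_1-\xi^*|\ge\beta^2$. Let $\omega_0,\dots,\omega_n\in\R^n$ be the vertices of a regular simplex inscribed in the unit sphere, and let $\omega_N\coloneqq-\omega_0$. After a rotation of this system, all $\omega_l$ make an angle at least $1/C$ with $\Pi x_1-\xi^*$ and with $\Pi y_1-\xi^*$.

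Choose $b^l\in\Rel$ with $\Pi b_1^l$ on the ray from $\xi^*$ in direction $\omega_l$, such that $m(b^l)\approx t$ for $l\le n$ and $m(b^N)\approx t-\beta^5/2$. Then \eqref{far} applies to all pairs in $\{b^0,\dots,b^N,x\}$, and likewise with $y$ in place of $x$. Lemma~\ref{ATV} provides rigid motions $R_x$ and $R_y$ for these two sets.

The simplex with vertices $b_1^0,\dots,b_1^N$ has substantial volume. Indeed, the convex hull of $\Pi b_1^0,\dots,\Pi b_1^n$ contains a ball of radius $\beta^2/n$. The $2$-Lipschitz affine function $h+h\circ R_x-t$ is negligible at $b_1^0,\dots,b_1^n$, and hence on bounded parts of their affine hull. At $b_1^N$ it is $\approx-\beta^5/2$, so $b_1^N$ has substantial distance from this hull.

It follows that $R_x\approx R_y$ on the unit ball, and so $|x_1-y_1|\approx|x_2-y_2|$. By Lemma~\ref{ATV}, there is a rigid motion $R_t$ with $R_tz_1\approx z_2$ on $\mathcal B_t$.

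\emph{Step 3 (Joining the bands):} If $|t-t'|\le\beta^5/4$, the simplex of Step~2 lies in both bands, and thus $R_t\approx R_{t'}$. A moderate number of such steps covers all levels. We obtain a rigid motion $R$ with
\begin{equation}\label{below}
Rz_1\approx z_2\qquad\text{whenever }-\vr^{17}\le m(z)\le m^*-\beta .
\end{equation}
The same $R$ serves for all substantial $\beta\le\vr^{20}$, because it is determined by a simplex constructed for $\beta=\vr^{20}$ and $t=-\vr^{17}/2$. Consequently, \eqref{below} also holds for some negligible $\beta$.

\emph{Step 4 (The top):} It remains to consider $z$ with $m(z)\approx m^*$. Move from $\Pi z_1$ in two opposite directions until $m_1$ has dropped by a sufficiently large negligible amount. We find $x,y\in\Rel$ covered by \eqref{below}, with $\Pi z_1=(1-\tau)\Pi x_1+\tau\Pi y_1$ for some $\tau\in[0,1]$, and with $m_1\approx m^*$ on this segment. Lemma~\ref{sublevel} gives
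\[
|\Pi(z_2-x_2)|\preceq|\Pi(z_1-x_1)|,\qquad|\Pi(z_2-y_2)|\preceq|\Pi(z_1-y_1)|.
\]
By \eqref{below} and $m(x)\approx m(y)$, we also have $|\Pi(x_2-y_2)|\approx|\Pi(x_1-y_1)|$. Therefore, $\Pi z_2\approx(1-\tau)\Pi x_2+\tau\Pi y_2$. Concavity yields $h(z_i)\succeq(1-\tau)h(x_i)+\tau h(y_i)$ for $i=1,2$, and the sum of these two inequalities is an equality up to a negligible error. Thus $z_i\approx(1-\tau)x_i+\tau y_i$ for $i=1,2$, and $Rz_1\approx z_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MP} for $N\ge4$]
Assume \eqref{violation} with $k=20^{2N+3}$. We apply Lemma~\ref{direction} to both subgraphs, with $v=\e$, $\gamma=\vr/2$, and $\sigma_l=\vr^{20^{l+1}}$. Some $l\le2N$ works for both. With $\sigma\coloneqq\sigma_l$, we have $\vr^k\le\sigma^{40}$, and there are unit vectors $a_i$ such that
\[
a_i\cdot\nu\ge\vr^2/8\quad\text{for }\nu\in\Nor_i(\sigma),\qquad a_i\cdot x\le\sigma^{19}\quad\text{for }x\in S_i .
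\]
Choose $t_i\in[\frac12,2]$ so that $v_1\coloneqq t_1a_1+\vr^3\e$ and $v_2\coloneqq t_2a_2-\vr^3\e$ are unit vectors. Then $v_i\cdot\nu\ge\vr^3$ on $\Nor_i(\sigma)$, and
\[
v_1\cdot z_1+v_2\cdot z_2\le4\sigma^{19}+\vr^3w(z)\le5\sigma^{19}-\vr^4\|z\|^2\qquad\text{for }\|z\|\le\sigma .
\]
By Lemma~\ref{localize}, the left-hand side is the function $m$ of a graph pair of size $\sigma/4$, to which Proposition~\ref{cap} applies. In the original coordinates, we obtain an orthogonal matrix $R$ with $Rz_1\approx z_2$ for $\|z\|\le2\sigma^{19}$.

For these $z$ we have $w(z)\approx b\cdot z_2$, where $b\coloneqq R\e-\e$. As $b\cdot\e\le0$, the function $\xi\mapsto b\cdot(\xi,u_2(\xi))$ is convex, and it vanishes at $0$. By \eqref{violation}, it is negative at all points of intrinsic distance $\sigma^{19}$ from $0$ in $S_2$. A line through $0$ contains such points on both sides of $0$, a contradiction.
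\end{proof}

\section{Stability of closed hypersurfaces}\label{sec:closed}
We return to the bodies $K_1,K_2$ and the closed correspondence $\Rel$ in \eqref{counter}.

\begin{proposition}[One-sided estimate]\label{onesided}
If the inradius $r$ of $K_1$ is substantial, then $|p_1-q_1|\preceq|p_2-q_2|$ for all $p,q\in\Rel$.
\end{proposition}

\begin{proof}
Suppose that $\beta\coloneqq|p_1-q_1|-|p_2-q_2|$ is substantial. We construct a graph pair which violates Theorem~\ref{MP}.

\emph{Step 1 (A contact point):} Let $\nu_0$ be a normal at $p_2$, and put $o\coloneqq p_2+c\nu_0$. The maximum of $|z_1-p_1|^2-|z_2-o|^2$ over $\Rel$ is positive for $c=\beta^2/4$ and at most $-3$ for $c=2$. We fix $c\in[\beta^2/4,2]$ for which it equals $-c^2/2$. Let $\lambda\coloneqq c^2/16$ and
\[
H(z)\coloneqq(1+\lambda)|z_1-p_1|^2-|z_2-o|^2 .
\]
After translating the bodies, $H$ attains its maximum over $\Rel$ at $0=(0,0)$, and $-c^2/2\le H(0)\le-c^2/2+\lambda$. With $b_1\coloneqq-(1+\lambda)p_1$ and $b_2\coloneqq-o$, we get
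\begin{equation}\label{contact}
2b_1\cdot z_1-2b_2\cdot z_2\le|z_2|^2-|z_1|^2-\lambda|z_1|^2\qquad\text{for }z\in\Rel.
\end{equation}
Moreover, $c\le|b_2|\le3$ and $|b_1|^2-|b_2|^2\le H(0)+2\lambda\le-c^2/4$. In particular, $|b_2|-|b_1|\ge c^2/24$.

\emph{Step 2 (Transversality):} Set $\theta\coloneqq c^2/100$ and $\sigma_0\coloneqq(\mu\beta r)^{100}$. Let $z\in\Rel$, and let $\nu$ be a normal at $z_2$ with $\nu\cdot(z_2-o)\le\theta$. Then the polygon through $o$, $o+\theta\nu$, and $z_2$ is exterior. By \eqref{BF},
\[
|z_1-p_1|^2+c^2\preceq d_2(p_2,z_2)^2+c^2\le(|z_2-o|+2\theta)^2\le|z_2-o|^2+16\theta .
\]
Thus $H(z)\le-3c^2/4$. This is impossible for $z_2\in\Sigma_2(\sigma_0)$, since then $|z_1|,|z_2|\preceq\sigma_0$. Therefore,
\begin{equation}\label{trans}
b_2\cdot\nu\ge\theta/2\quad\text{on }\Nor_2(\sigma_0),\qquad b_1\cdot\nu\ge-2\sigma_0\quad\text{on }\Nor_1(\sigma_0),
\end{equation}
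where the second inequality holds because $p_1\in K_1$.

\emph{Step 3 (Passage to heights):} Let $k$ be as in Theorem~\ref{MP}. If $-v$ is the center of an inscribed ball of $K_1$, then $v\cdot\nu\ge r/2$ on $\Nor_1(\sigma_0)$. We apply Lemma~\ref{direction} with $\sigma_{l+1}=\sigma_l^{k+2}$. It yields a substantial $\sigma\le\sigma_0$ and a unit vector $a$ with
\[
a\cdot\nu\ge r^2/8\quad\text{on }\Nor_1(\sigma),\qquad a\cdot x\le\delta\coloneqq\sigma^{k+1}\quad\text{on }K_1 .
\]
Let $z\in\Rel$ with $z_1\in\Sigma_1(\sigma)$. The half-lines from $0$ and $z_1$ in direction $a$ are exterior. Joining them within the hyperplane $\{a\cdot x=\delta\}$, we obtain $|z_2|\preceq d_1(0,z_1)\le|z_1|+2\delta-a\cdot z_1$. Hence
\begin{equation}\label{chords}
|z_2|^2-|z_1|^2\preceq2\sigma(2\delta-a\cdot z_1).
\end{equation}

Choose $\kappa>0$ with $|b_1+\kappa a|=|b_2|$, and note that $\sigma\le c^2/24\le\kappa\le6$. Let $v_1\coloneqq(b_1+\kappa a)/|b_2|$ and $v_2\coloneqq b_2/|b_2|$. By \eqref{trans}, these unit vectors satisfy $v_i\cdot\nu\ge\gamma\coloneqq c^2r^2/1000$ on $\Nor_i(\sigma)$. By \eqref{contact} and \eqref{chords},
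\[
v_1\cdot z_1-v_2\cdot z_2\preceq\frac{12\delta}c-\frac\lambda6|z_1|^2 .
\]
Lemma~\ref{localize} now gives a graph pair of size $\vr=\sigma/4$ for which the left-hand side is $w(z)$. Since $12\delta/c\le\vr^k/2$ and $\lambda\gamma^2/6\ge\vr$, this pair satisfies \eqref{violation}, a contradiction.
\end{proof}

Bodies which collapse to a hyperplane can be treated directly.

\begin{proposition}[Thin bodies]\label{thin}
If $K_1$ and $K_2$ have negligible width, then $\ext\Rel\approx0$.
\end{proposition}

\begin{proof}
Choose coordinates with $0\in K_i$ and $h\approx0$ on $K_i$, and let $D_i\coloneqq\Pi K_i$. A point of $\Sigma_i$ is \emph{upper} if it has a normal with $\nu\cdot\e\ge0$, and \emph{lower} if it has one with $\nu\cdot\e\le0$. These two sets are closed. They intersect in the \emph{rim}, the part of $\Sigma_i$ over $\partial D_i$.

By \eqref{BF}, $d_i(x,y)\approx|x-y|$ if $x$ and $y$ are both upper or both lower. The same follows for arbitrary $y$ if $\dist(\Pi x,\partial D_i)\approx0$. This proves the claim if $D_1$ and $D_2$ have negligible inradius. By symmetry, we may thus assume that $D_2$ contains a ball with center $\xi^*$ and substantial radius $r$.

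\emph{Step 1 (Common rim points):} Fix a substantial $\lambda\le1/4$. For each unit vector $\omega\in\R^n$, let $\xi^0$ maximize $\omega\cdot\xi+\lambda|\xi|^2$ on $D_2$, and choose $z^\omega\in\Rel$ with $\Pi z_2^\omega=\xi^0\in\partial D_2$. We claim that $s\coloneqq\dist(\Pi z_1^\omega,\partial D_1)$ is negligible.

Suppose that $s$ is substantial. With $\omega'\coloneqq\omega+2\lambda\xi^0$, we have $\omega'\cdot(\xi-\xi^0)\le-\lambda|\xi-\xi^0|^2$ on $D_2$. Put $\tau\coloneqq\lambda s^2/32$ and $\xi^\tau\coloneqq\xi^0+\tau(\xi^*-\xi^0)$. As $n\ge2$, there is a chord of $D_2$ through $\xi^\tau$ orthogonal to $\omega'$. It lies within distance $(2\tau/\lambda)^{1/2}=s/4$ of $\xi^0$.

Choose $p,q,x^\pm\in\Rel$ such that $p_2,q_2$ lie over the ends of this chord, and $x_2^\pm$ are the upper and the lower point over $\xi^\tau$. The four partners on $\Sigma_1$ are within intrinsic distance $s/2$ of $z_1^\omega$. So they lie on one side of the rim, where intrinsic distances are almost Euclidean. The distances of $x_1^\pm$ from $p_1$ and $q_1$ therefore place both points negligibly close to the same point of $[p_1,q_1]$. Hence $d_1(x_1^+,x_1^-)\approx0$. This contradicts $d_2(x_2^+,x_2^-)\ge2\tau r$.

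\emph{Step 2 (Conclusion):} By Step~1, $|x_1-z_1^\omega|\approx|x_2-z_2^\omega|$ for all $x\in\Rel$ and all $\omega$. Lemma~\ref{ATV} gives a rigid motion $R$ with $Rz_1^\omega\approx z_2^\omega$ for all $\omega$. For $x\in\Rel$, the affine function $y\mapsto|Rx_1-y|^2-|x_2-y|^2$ is then negligible on $\conv\{z_2^\omega\}$. A comparison of support functions shows that this hull contains a point $y$ with $|x_2-y|\preceq\lambda$. Thus $|Rx_1-x_2|\preceq2\lambda$ and $\ext\Rel\preceq4\lambda$. As $\lambda$ was an arbitrary substantial number, the claim follows.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{main}]
By John's ellipsoid theorem, the width of a convex body is at most $2N$ times its inradius. If both inradii are negligible, Proposition~\ref{thin} therefore contradicts \eqref{counter}. So we may assume that the inradius $r$ of $K_1$ is substantial.

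Suppose that $K_2$ has negligible width, say in the direction $\e$. As in the proof of Lemma~\ref{maps}, there is a continuous map $\tilde F\colon\Sigma_1\to\R^N$ with $\tilde F(z_1)\approx z_2$ on $\Rel$. By the Borsuk--Ulam theorem, $\Pi\circ\tilde F$ takes the same value at two points $x_1,y_1$ which are opposite with respect to the center of an inscribed ball. Then $|x_1-y_1|\ge2r$, whereas their partners satisfy $x_2\approx y_2$. This is excluded by Proposition~\ref{onesided}.

Hence both inradii are substantial. Applying Proposition~\ref{onesided} in both directions gives $\ext\Rel\approx0$, which contradicts \eqref{counter}. This proves the theorem for $N=3$ and, by induction, for all $N\ge4$.
\end{proof}

\section{Examples}\label{sec:examples}
\subsection{Example 1 (The exponent cannot exceed $1/2$)}
Let $K_1$ be a cube of diameter $1/2$. Let $K_2$ be obtained by attaching a pyramid of small height $s$ to its top facet, with apex over the center. The vertical projection of the pyramid onto the facet, extended by the identity, changes lengths by a factor $1+O(s^2)$. Its graph therefore has intrinsic distortion $O(s^2)$. The center of the facet is the midpoint of two opposite vertices, and rigid motions preserve midpoints. Any rigid motion thus makes an error of at least $s/2$ at one of these three points. Consequently, $\alpha\le1/2$ in Theorem~\ref{main}. Our proof loses powers at many places and does not decide whether $\alpha=1/2$ is admissible.

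\subsection{Example 2 (Necessity of the hypotheses)}
The theorem fails for $N=2$, since any two closed convex curves of equal length are intrinsically isometric. For $N\ge3$, both hypersurfaces have to be convex. Indeed, reflecting a small cap of a round sphere in the hyperplane of its boundary produces an isometric hypersurface which is not congruent to the sphere.

\end{document}
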